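\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\di}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\xf}{\mathbf x}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\title{Limiting spectral law for random quantum channels of fixed Kraus rank}
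\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quantum channel on $N\times N$ matrices is a non-Hermitian matrix of size $N^2$. We study Haar distributed channels with a fixed number $d$ of Kraus operators. These depend on only a bounded number of random parameters per eigenvalue. Our main result is that, for every $d\ge2$, the empirical eigenvalue distribution converges to a deterministic law, the Brown measure of a sum of tensor products of operators from free probability. The same holds for transfer operators of Gaussian matrix product states, and for random Lindblad generators with a Hamiltonian part and any fixed number of jump operators. We also show that a bounded number of Gaussian Kraus operators regularizes the spectrum of an arbitrary bounded matrix.
\end{abstract}

\section{Introduction}

The global eigenvalue distribution of a non-Hermitian random matrix is understood best when the matrix contains a lot of randomness. For independent, identically distributed entries the limit is the circular law \cite{Girko,TV}. This law survives in sparse matrices as long as the number of nonzero entries per row diverges \cite{RT}. When that number stays bounded the limit changes, and its existence was proved much later by different arguments \cite{SSS}.

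In quantum information the role of a Markov matrix is played by a \emph{quantum channel}
\begin{equation}\label{eq:channel}
 x\longmapsto\sum_{i=1}^dK_ixK_i^*,\qquad \sum_{i=1}^dK_i^*K_i=1,
\end{equation}
acting on $N\times N$ matrices $x$. Its matrix is $\sum_iK_i\otimes\overline K_i$, and the Kraus rank $d$ corresponds to the number of entries per row. The standard random channel, introduced by Bruzda, Cappellini, Sommers and \.Zyczkowski \cite{BCSZ}, takes the $K_i$ to be the blocks of a Haar distributed isometry. They conjectured a circular law for $d=N^2$, a regime that we do not consider. The opposite regime, $d$ fixed and $N\to\infty$, is the relevant one for quantum expanders \cite{Hastings} and for matrix product states. There \eqref{eq:channel} is the transfer operator, $d$ is the physical dimension and $N$ is the bond dimension.

Rigorous work on fixed $d$ has mostly concerned upper bounds on the second eigenvalue \cite{GJN,Hastings,LPG}. The closest result on the bulk of the spectrum is due to Lancien, Oliveira Santos and Youssef \cite{LOY}. They find the limiting law when the $K_i$ are Hermitian, so that the channel is self-adjoint, and they leave the non-Hermitian case open. The same question arises in continuous time for random Lindblad generators, whose spectra have been studied numerically and by heuristic free probability \cite{COOG,DLTCZ,SRP}; see \cite{SRD} for a review.

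In this paper we prove that the eigenvalue distribution of the Haar channel converges for every fixed $d\ge2$, and we identify the limit. The proof also covers Gaussian transfer operators and Lindblad generators. To our knowledge, the existence of a limit was not known for Haar channels at any fixed $d\ge2$.

Let $X$ be one of these matrices. Girko's method reduces the problem to the Hermitian matrices
\begin{equation}\label{eq:herm}
 \mathbf H^z=\begin{pmatrix}0&X-z\\X^*-\bar z&0\end{pmatrix},\qquad z\in\C,
\end{equation}
and the difficulty is to exclude an accumulation of their eigenvalues near zero. Our starting point is a mechanism from the work of Alt, Erd\H os and Kr\"uger \cite{AEK} on independent entries with a variance matrix $S$. The diagonal blocks of the resolvent of $\mathbf H^z$ at $\ii\eta$ are described there by two positive vectors $v_1,v_2$. The Dyson equation controls only their product, so it does not see the direction in which one grows and the other shrinks. This direction is removed by the exact identity $\langle v_1\rangle=\langle v_2\rangle$, which holds because $X-z$ is square. If $S$ is \emph{flat}, i.e., its entries are comparable, one obtains
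\begin{equation}\label{eq:AEK}
 1\ \ge\ \langle v_1,Sv_2\rangle\ \gtrsim\ \langle v_1\rangle\langle v_2\rangle\ =\ \langle v_1\rangle^2
\end{equation}
uniformly in $\eta>0$. We apply this reasoning to the random resolvent itself, at every scale.

There are two obstacles. First, the analogue of $S$ is far from flat. The matrix $X$ has $N^2$ rows and $O(N^2)$ random parameters, and it has many pairs of test vectors that are not coupled to first order by any variation of the parameters. We prove that no such pair consists of approximate left and right null vectors of $X-z$. Second, $X$ depends on both $K_i$ and $K_i^*$, whereas the first inequality in \eqref{eq:AEK} requires holomorphic dependence on the noise. We therefore move the parameters slightly into the complex domain and come back by subharmonicity.

Several ingredients have precedents. Regularization of the logarithmic determinant by Gaussian noise is due to \'Sniady \cite{Sniady}. Lower bounds obtained by complexifying a stationary parameter go back to Herman \cite{Herman} and Sorets and Spencer \cite{SoS}. Lemma~\ref{lem:growth} is a matrix version of the unique neighbour arguments for sparse matrices \cite{RT,SSS}. The full rank property of null vectors resembles no-gaps delocalization \cite{RV}, and the covering argument behind it follows the idea of Jung's rank theorem for free entropy dimension \cite{Jung}.

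We finally mention recent progress on a related problem. Convergence to the Brown measure for polynomials in independent $N\times N$ matrices was proved for quadratic polynomials in Ginibre matrices in \cite{CGH}, and in any degree for Ginibre, GUE and more general matrices in \cite{Han1,CKMYZ,Han2}. Those results do not apply to $\sum_iK_i\otimes\overline K_i$. As a function of the first tensor factors, this matrix has coefficients whose size grows with $N$ and which are correlated with the variables.

\paragraph{Notation}
We write $M_N$ for the complex $N\times N$ matrices and $n=N^2$. The trace $\tr$ is always normalized, $\norm{x}$ is the operator norm, $\norm{x}_2^2=\tr x^*x$, and $s_1(x)\ge s_2(x)\ge\dots$ are the singular values. For tuples, $\norm{Z}=\max_j\norm{Z_j}$ and $\norm Z_2^2=\sum_j\norm{Z_j}_2^2$. A linear map $M$ on $M_N$ is regarded as an $n\times n$ matrix. Its transpose is defined by $\tr(l\,Mr)=\tr((M^tl)\,r)$, so the transpose of $x\mapsto axb$ is $l\mapsto bla$. Ginibre and GUE matrices have entries of variance $1/N$. An event holds \emph{with high probability} if its probability tends to one. Constants $c,C>0$ may depend on the model and on the fixed parameters $z,\eps$, but not on $N$.

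In a von Neumann algebra with a faithful normal tracial state $\tau$, the Fuglede--Kadison determinant is $\Delta(x)=\exp\tau(\log|x|)$. It is multiplicative, and it is positive for a circular element. The function $\xi\mapsto\log\Delta(\xi x+y)$ is subharmonic \cite{Brown}. In particular,
\begin{equation}\label{eq:phase}
 \Delta(x+y)\ge\Delta(y)\quad\text{whenever $\Delta(\ee^{\ii\varphi}x+y)$ does not depend on $\varphi\in\mathbb R$.}
\end{equation}

\section{Main results}

Fix $d$. Let $G_1,\dots,G_d$ be independent Ginibre matrices multiplied by $d^{-1/2}$, and let $G$ be the $dN\times N$ matrix with these blocks. Let $H$ be an independent GUE matrix.

\medskip\noindent\textbf{Models}:
\begin{enumerate}[(A)]
\item \emph{Haar channel}, $d\ge2$: $\ Xx=\sum_iK_ixK_i^*$ with $K_i=G_i(G^*G)^{-1/2}$. These are the blocks of a Haar isometry $\C^N\to\C^{dN}$.
\item \emph{Gaussian transfer operator}, $d\ge2$: $\ Xx=\sum_iG_ixG_i^*$.
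\item \emph{Lindblad generator}, $d\ge1$, with fixed $\alpha\in\mathbb R\setminus\{0\}$:
\[ Xx=-\ii\alpha[H,x]+\sum_iG_ixG_i^*-\tfrac12\big(G^*Gx+xG^*G\big). \]
\end{enumerate}

Let $\mathcal A$ be the tracial von Neumann algebra generated by free circular elements $c_1,\dots,c_d$ and a free semicircular element $s$, all of variance one.

\begin{defi}[Limiting law]
In the formula for $X$, replace $G_i$ by $d^{-1/2}c_i$, replace $H$ by $s$, and replace each map $x\mapsto axb$ by $a\otimes b$. This gives an element $\xf\in\mathcal A\,\bar\otimes\,\mathcal A^{\mathrm{op}}$. Its Brown measure $\mu$ is the compactly supported probability measure determined by
\begin{equation}\label{eq:brown}
 \int\log|w-z|\,\mu(\di w)=\log\Delta(\xf-z),\qquad z\in\C .
\end{equation}
\end{defi}

In model (A), for example, $\xf=\sum_ik_i\otimes k_i^*$ with $k_i=c_i(\sum_jc_j^*c_j)^{-1/2}$.

\begin{pro}[Properties of $\mu$]\label{pro:mu}
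In models (A) and (B), the measure $\mu$ is rotationally symmetric, has no atom at zero, and is supported in $\{|z|\le d^{-1/2}\}$.
\end{pro}

Let $\mu_X$ be the uniform probability measure on the $n$ eigenvalues of $X$, counted with multiplicity.

\begin{thm}[Limiting law at fixed rank]\label{thm:main}
In each of the models (A), (B) and (C), $\mu_X\to\mu$ weakly in probability as $N\to\infty$.
\end{thm}

For large fixed $d$, model (B) may be deformed by an arbitrary matrix. We call the following model (D).

\begin{thm}[Arbitrary deformation]\label{thm:def}
There is an absolute constant $d_0$ with the following property. Fix $d\ge d_0$, let $D=D_N$ be deterministic linear maps on $M_N$ with $\sup_N\norm{D_N}<\infty$, and put $Xx=Dx+\sum_iG_ixG_i^*$. Suppose that the $*$-moments of $X$ converge in probability to those of an element $\xf$ of a tracial von Neumann algebra. Then $\mu_X$ converges weakly in probability to the Brown measure of $\xf$.
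\end{thm}

The trace of $x\mapsto axb$ is $\tr a\,\tr b$. By asymptotic freeness \cite{AGZ}, the hypothesis on moments therefore holds whenever $Dx=\sum_{j\le m}a_jxb_j$ with $m$ fixed and with bounded matrices $a_j,b_j$ converging jointly in $*$-moments. Rescaling $D$ shows that the noise may have any fixed positive strength. Without noise the conclusion fails, for instance when $D$ is multiplication by a Jordan block. Note that the noise consists of $dn$ Gaussian variables, compared with $n^2$ in \cite{Sniady}.

\begin{rem}
We do not compute the density of $\mu$. In particular, we do not prove that its support fills the disk in Proposition~\ref{pro:mu}. The theorems say nothing about $o(n)$ outlying eigenvalues. Our proof for model (C) uses $\alpha\ne0$.
\end{rem}

\subsection{Short outline of the proof}

Put $M=X-z$ and
\begin{equation}\label{eq:u}
 u_\eta=\tfrac12\tr\log(M^*M+\eta^2),\qquad U_\eta=\tfrac12\tau\log(|\xf-z|^2+\eta^2),\qquad\eta\ge0 .
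\end{equation}
For $\eta>0$, convergence of moments gives $u_\eta\to U_\eta$. We have to prove the same for $\eta=0$.

The matrix $X$ is a holomorphic function of a tuple $S$ of GUE matrices. We first replace $S$ by $Z=S+\eps\Gamma$, where $\Gamma$ is a tuple of Ginibre matrices. The diagonal blocks of $(\mathbf H^z-\ii\eta)^{-1}$ are $\ii v_1$ and $\ii v_2$, with
\begin{equation}\label{eq:v}
 v_1=\eta(MM^*+\eta^2)^{-1},\qquad v_2=\eta(M^*M+\eta^2)^{-1}.
\end{equation}
Gaussian integration by parts bounds $\tr(v_1\cS[v_2])$, where $\cS$ is the covariance operator of the derivative of $X$. The matrices $v_1$ and $v_2$ have the same eigenvalues. Hence a fraction $\delta$ of small singular values produces left and right approximate kernels of the same dimension $\delta n$. Proposition~\ref{pro:flat} shows that $\cS$ couples these two spaces with strength at least $c\delta^C$. This replaces flatness in \eqref{eq:AEK}, and it yields a power bound on $\delta$ that is uniform in $N$.

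To prove Proposition~\ref{pro:flat}, we view approximate null vectors as $N\times N$ matrices. An expansion argument shows that their rank is at least of order $N$. A dimension count then shows that it is $N-o(N)$. For null vectors of full rank, vanishing of the coupling leads to an impossible algebraic identity.

To remove the perturbation, we use the family $\cos\theta\,S+\sin\theta\,S'$, where $S'$ is an independent copy of $S$. It has the law of $S$ for real $\theta$, and the law of $S+\eps\Gamma$ for imaginary $\theta$. Since $u_0$ is subharmonic in $\theta$, a lower bound at an imaginary point passes to the real axis.

\section{Flatness on approximate null vectors}\label{sec:flat}

\subsection{The complexified ensemble}

Let $q=2d+1$. For $Z\in M_N^q$ define
\[
 G_i=\frac{Z_{2i-1}+\ii Z_{2i}}{\sqrt{2d}},\qquad G_i'=\frac{Z_{2i-1}-\ii Z_{2i}}{\sqrt{2d}},\qquad H=Z_q .
\]
Let $G$ be the column of the $G_i$ and $G'$ the row of the $G_i'$. Define a column $V$ and a row $W$ by
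\[
 V=G(G'G)^{-1/2},\quad W=(G'G)^{-1/2}G'\quad\text{in (A)},\qquad V=G,\quad W=G'\quad\text{otherwise}.
\]
In (A) we have $WV=1$. In (C) put $A=-\ii\alpha H-\frac12WV$ and $B=\ii\alpha H-\frac12WV$, so that $WV+A+B=0$. Finally set
\[
 X(Z)x=\sum_iV_ixW_i+\begin{cases}0&\text{in (A), (B)},\\ Ax+xB&\text{in (C)},\\ Dx&\text{in (D)}.\end{cases}
\]
If $S$ is a tuple of independent GUE matrices, then $X(S)$ is the original model.

Let $\Omega_0$ be the set of Hermitian tuples of norm at most $3$ which, in (A), also satisfy $G^*G\ge1/20$. The smallest eigenvalue of $G^*G$ tends to $(1-d^{-1/2})^2$ \cite{BS}, so $S\in\Omega_0$ with high probability. Let $\Omega_t$ be the open $t$-neighbourhood of $\Omega_0$ in operator norm. Choose $\rho=\rho(d)\le1$ so small that, in (A) and on $\Omega_{3\rho}$, the matrix $G'G$ is within $1/80$ of a Hermitian matrix with spectrum in $[1/20,C]$. Then $(G'G)^{\pm1/2}$ are integrals of bounded resolvents over a fixed contour.

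Differentiating these integrals gives the following bounds on $\Omega_{3\rho}$. The matrices $V_i,W_i,A,B$ are holomorphic in $Z$ and bounded. Their differentials are bounded for the norm $\norm\cdot$ and for the norm $\norm\cdot_2$. As operators for $\norm\cdot_2$, the differentials are Lipschitz in $Z$, with respect to $\norm\cdot$, along any segment in $\Omega_{3\rho}$. We write $\di X[Y]$ for the derivative of $X$ in direction $Y$ and define
\[
 \nabla(r,l)=\sup\big\{|\tr(l\,\di X[Y]r)|:\ \norm Y_2\le1\big\},\qquad r,l\in M_N .
\]

For the rest of this section we fix $z$ with $|z|\notin\{0,1\}$ and $\eps\in(0,\rho/4]$, and we let
\[ Z=S+\eps\Gamma,\qquad M=X(Z)-z, \]
where $\Gamma$ is an independent tuple of independent Ginibre matrices. Then $Z\in\Omega_\rho$ with high probability. Given $S$, the matrices $G_i,G_i',H$ are independent, and each is a shifted multiple of a Ginibre matrix.

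\begin{pro}[Flatness]\label{pro:flat}
In each of the models (A)--(D) there are constants $c,C_1>0$ and events $\cG_N\subset\{Z\in\Omega_\rho\}$ with $\P(\cG_N)\to1$ on which the following holds. For all $\delta\in(0,1]$ and all $r,l\in M_N$ with $\norm r,\norm l\le1$ and $\norm r_2^2,\norm l_2^2\ge\delta$,
\begin{equation}\label{eq:flat}
 \norm{Mr}_2+\norm{M^tl}_2+\nabla(r,l)\ge c\,\delta^{C_1}.
\end{equation}
\end{pro}

Model (D) is treated in Appendix~\ref{app}. In the remainder of this section we consider (A), (B) and (C). In these models
\begin{equation}\label{eq:LR}
 Mx=\sum_{j=0}^pL_jxR_j,\qquad p\ge2 .
\end{equation}
The pairs $(L_j,R_j)$ are $(V_i,W_i)$ and $(1,-z)$ in (A) and (B). In (C) they are $(V_i,W_i)$, $(A,1)$ and $(1,B-z)$. Each of the four tuples $(L_j)$, $(L_j^*)$, $(R_j)$, $(R_j^*)$ consists of one nonzero scalar and $p$ further matrices, which we call $T_1,\dots,T_p$.

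\subsection{Expansion of subspaces}

For a projection $P$ let $Y(P)=(1-P)[T_1P,\dots,T_pP]$, an $N\times pN$ matrix.

\begin{lem}[Expansion]\label{lem:exp}
There is $\theta>0$ such that, with high probability, the following holds for each of the four tuples. If $P$ has rank $k\in[1,N-1]$, and the integer $0\le j<pk$ satisfies
\begin{equation}\label{eq:count}
 (N-k-j)(pk-j)\ge\tfrac65\,k(N-k),
\end{equation}
then $s_{j+1}(Y(P))\ge\theta$.
\end{lem}

\begin{proof}
Fix $P$, and let $e$ and $e_\perp$ be isometries onto the ranges of $P$ and $1-P$. Put $a=N-k$ and $b=pk$. We identify $Y(P)$ with the $a\times b$ matrix $Y=e_\perp^*[T_1e,\dots,T_pe]$, and we claim that, after a suitable conditioning, it has a density bounded by $(CN)^{ab}$.

In (B) this is clear after conditioning on $S$. In (C) the same applies to the blocks coming from $V$ or $W$. Given also $V$ and $W$, the matrices $A$ and $B$ are shifted nonzero multiples of a Ginibre matrix, which bounds the conditional density of the last block.

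In (A), the law of $(G,G')$ is invariant under $(G,G')\mapsto(UG,G'U^*)$ for unitary $U\in M_{dN}$. Condition on the orbit, and discard the orbits that do not occur for any $Z\in\Omega_\rho$. Then $V=UV^0$ and $W=W^0U^*$, where $U$ is Haar distributed and $V^0,W^0$ are bounded. Since $W^0V^0=1$, their singular values lie in $[c,C]$. For $T_i=V_i$, the matrix $Y$ is a rearrangement of $(1_d\otimes e_\perp)^*UV^0e$. This is distributed as a $da\times k$ corner of $U$ times a fixed square matrix with singular values in $[c,C]$. For $T_i=W_i$ we have $Y=e_\perp^*W^0U^*(1_d\otimes e)$, which is such a fixed matrix times an $a\times dk$ corner. The two adjoint cases are the same with $V^0$ and $(W^0)^*$ interchanged. For $a'+b'\le m$, an $a'\times b'$ corner $y$ of an $m\times m$ Haar unitary has the density \cite{Forrester,Hua}
\[
 \pi^{-a'b'}\prod_{i=1}^{b'}\frac{(m-i)!}{(m-a'-i)!}\ \det(1-y^*y)^{m-a'-b'}\le m^{a'b'},\qquad\norm y\le1 .
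\]
Both corners satisfy $a'+b'\le dN$, so the claim follows.

The projections of rank $k$ in $M_N$ have a $\theta$-net in operator norm of size $(C/\theta)^{2k(N-k)}$ \cite{Szarek}. Apply this to the range of a matrix of rank $j$, and use a volumetric net for the $j\times b$ coefficients. It follows that $\{\norm Y\le C,\ s_{j+1}(Y)\le C\theta\}$ is covered by $(C/\theta)^{2j(a+b-j)}$ operator norm balls of radius $C\theta$. Each lies in a Euclidean ball of radius $C\theta\min(a,b)^{1/2}$. As $\max(a,b)\ge N/2$, its volume is at most $(C\theta^2/N)^{ab}$. Thus this set has probability at most $C^{ab}\theta^{2(a-j)(b-j)}$.

On $\Omega_\rho$ the map $P\mapsto Y(P)$ is Lipschitz. By \eqref{eq:count}, a union bound over the net of projections gives the failure probability $(C\theta^{2/5})^{k(N-k)}$. For small $\theta$, the sum over $k$ and $j$ tends to zero.
\end{proof}

The choice $j=\lfloor\min(k,N-k)/10\rfloor$ always satisfies \eqref{eq:count}. Hence
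\begin{equation}\label{eq:noinv}
 \sum_i\norm{(1-P)T_iP}_2^2\ge\frac{\theta^2}{10}\min(\tr P,1-\tr P)\qquad\text{for all projections }P.
\end{equation}
For small ranks Lemma~\ref{lem:exp} gives more. Put $\kappa=1/(25p+1)$ and
\[
 \lambda(r)=s_{\lceil\kappa N\rceil}(r)+\norm{Mr}_2,\qquad\lambda^t(l)=s_{\lceil\kappa N\rceil}(l)+\norm{M^tl}_2 .
\]

\begin{lem}[Growth of the rank]\label{lem:growth}
On the event of Lemma~\ref{lem:exp}, and for $Z\in\Omega_\rho$, all $r\in M_N$ and $1\le k\le N$ satisfy
\begin{equation}\label{eq:growth}
 s_k(r)\le C(N/k)^C\lambda(r).
\end{equation}
The same holds with $\lambda^t$ in place of $\lambda$.
\end{lem}

\begin{proof}
The bound is trivial for $k>\kappa N$. Let $k\le\kappa N$, and let $e:\C^k\to\C^N$ be an isometry. The integer $j=\lfloor(p-\frac54)k\rfloor$ satisfies \eqref{eq:count}. Hence $(1-ee^*)[T_1e,\dots,T_pe]$ is bounded below by $\theta$ on a subspace of codimension less than $5k/4$. For $\xi$ in this subspace and $\xi_0\in\C^k$, the norm of $e\xi_0+\sum_iT_ie\xi_i$ is at least $\max(\theta\norm\xi,\norm{\xi_0}-C\norm\xi)$. So $[e,T_1e,\dots,T_pe]$ is bounded below by a constant on a subspace of $\C^{(p+1)k}$ of codimension less than $5k/4$.

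Let $r_k=e\Sigma f^*$ be the part of the singular value decomposition of $r$ with the $k$ largest singular values. By \eqref{eq:LR},
\[
 Mr_k=\mathbf L(1_{p+1}\otimes\Sigma)\mathbf R^*,\qquad\mathbf L=[L_0e,\dots,L_pe],\quad\mathbf R=[R_0^*f,\dots,R_p^*f].
\]
This matrix has the same nonzero singular values as $|\mathbf L|(1_{p+1}\otimes\Sigma)|\mathbf R|$. The latter is bounded below by $c\,s_k(r)$ on a subspace of dimension greater than $(p+1)k-5k/2\ge k/2$. Thus $s_{\lfloor k/2\rfloor+1}(Mr_k)\ge c\,s_k(r)$.

Put $m=\lfloor k/(4p+4)\rfloor$ and $k'=k+m+1$. We have $r=r_k+r'+r''$, where $r'$ has rank at most $m$ and $\norm{r''}=s_{k'}(r)$. The rank of $Mr'$ is at most $k/4$. Weyl's inequalities give, for some index $i>k/4$,
\[
 c\,s_k(r)\le s_i(Mr)+C s_{k'}(r)\le2(N/k)^{1/2}\norm{Mr}_2+Cs_{k'}(r).
\]
Since $k'\ge(1+\frac1{4p+4})k$, the index exceeds $\kappa N$ after at most $C\log(N/k)$ iterations. This proves \eqref{eq:growth}. For $M^t$ we use the tuples $(R_j)$ and $(L_j^*)$.
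\end{proof}

\subsection{A dimension count}

For $r\in M_N$ let $P$ and $Q$ be the projections onto the ranges of $r$ and $r^*$. We linearize the equation $M(Z)r=0$ together with the constraint that the rank of $r$ is fixed. This gives the map
\[
 \cJ_{Z,r}(Y,y)=\big(\di X[Y]r+My,\ (1-P)y(1-Q)\big),\qquad(Y,y)\in M_N^q\times M_N .
\]
The unknown $r$ has $n$ coordinates. The next lemma says that a typical $Z$ admits no solution at which there are substantially more than $n$ independent equations.

\begin{lem}[Overdetermined solutions]\label{lem:sard}
For all $\beta,\sigma\in(0,1)$ there is $\zeta>0$ such that, with high probability, no $r\in M_N$ has all of the following properties:
\begin{enumerate}[(i)]
\item the nonzero singular values of $r$ lie in $[\sigma,1/\sigma]$;
\item $Mr$ is within $\zeta$, in $\norm\cdot_2$, of a matrix of rank at most $\beta N$;
\item $\cJ_{Z,r}$ has at least $(1+3\beta)n$ singular values that are at least $\sigma$.
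\end{enumerate}
The same holds with $X^t,M^t$ in place of $X,M$.
\end{lem}

\begin{proof}
Constants here may depend on $\beta$ and $\sigma$, but not on $\zeta$. The pairs $(Z,r)$ with $Z\in\Omega_\rho$ that satisfy (i)--(iii) form a set that is bounded in operator norm. Split it into $(C/\gamma)^{2(q+1)n}$ pieces of diameter at most $\gamma\le\rho$ in this norm. The matrix of low rank in (ii) can be chosen with bounded operator norm. Such matrices are products of bounded $N\times\lfloor\beta N\rfloor$ and $\lfloor\beta N\rfloor\times N$ matrices, so they have a $\zeta$-net of size $(C/\zeta)^{4\beta n}$. Split each piece further according to a point of this net that is within $2\zeta$ of $Mr$.

Fix a point $(Z_0,r_0)$ in one of the resulting pieces, and write $\cJ_0=\cJ_{Z_0,r_0}$. Let $(Z,r)$ and $(Z',r')$ lie in the same piece, and let $w$ be their difference. By the bounds on the differentials,
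\[
 \norm{\di X(Z_0)[Z-Z']r_0+M(Z_0)(r-r')}_2\le\norm{M(Z)r-M(Z')r'}_2+C\gamma\norm w_2\le4\zeta+C\gamma\norm w_2 .
\]
By (i), the projections $P$ and $Q'$ are within $2\gamma/\sigma$ of $P_0$ and $Q_0$. Since $(1-P)(r-r')(1-Q')=0$, the second component of $\cJ_0w$ has norm at most $C\gamma\norm w_2$. We can therefore fix $\gamma$, independently of $\zeta$, so that
\[
 \norm{\cJ_0w}_2\le4\zeta+\tfrac\sigma2\norm w_2 .
\]
Let $\Pi$ be the spectral projection of $|\cJ_0|$ for $[0,\sigma)$. By (iii), its rank is at most $(q-3\beta)n$. From $\sigma\norm{(1-\Pi)w}_2\le\norm{\cJ_0w}_2$ we get
\[
 \norm w_2\le2\norm{\Pi w}_2+8\zeta/\sigma .
\]
Hence the piece is covered by $(C/\zeta)^{2(q-3\beta)n}$ balls of radius $C\zeta$ for $\norm\cdot_2$.

The density of $Z$ is at most $(CN)^{qn}$, so $Z$ lies in a given ball of radius $C\zeta$ with probability at most $(C\zeta)^{2qn}$. The total probability is at most
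\[
 C^n\,\zeta^{-4\beta n}\,\zeta^{-2(q-3\beta)n}\,\zeta^{2qn}=(C\zeta^{2\beta})^n ,
\]
which tends to zero for small $\zeta$. The proof for $M^t$ is identical.
\end{proof}

\subsection{The equations for a vanishing coupling}

We now make the derivative of $X$ explicit in a family of directions $Y(h)$, where $h$ is a tuple of matrices and $\norm{Y(h)}_2\le C\norm h_2$. In (B) and (C), $h$ consists of the variations of $V_i$, $W_i$ and $H$. In (A), we take $h\in M_d(M_N)$ and vary $(G,G')$ in the direction $(hG,-G'h)$. This leaves $G'G$ unchanged to first order, so $(V,W)$ moves in the direction $(hV,-Wh)$. In all cases
\begin{equation}\label{eq:Lambda}
 \tr\big(l\,\di X[Y(h)]r\big)=\sum_a\tr\big(h_a\Lambda_a(r,l)\big),\qquad\text{and hence}\quad\norm{\Lambda(r,l)}_2\le C\,\nabla(r,l).
\end{equation}
The components of $\Lambda(r,l)$ are
\begin{align*}
 \text{(A)}\quad&V_irW_jl-lV_irW_j,\\
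 \text{(B)}\quad&rW_il,\quad lV_ir,\\
 \text{(C)}\quad&rW_il-\tfrac12(rl+lr)W_i,\quad lV_ir-\tfrac12V_i(rl+lr),\quad-\ii\alpha[r,l].
\end{align*}
The next lemma is purely algebraic. It is valid when $V_i,W_i,A,B$ and one of $r,l$ lie in an algebra, and the other lies in a bimodule over that algebra.

\begin{lem}\label{lem:alg}
Suppose that $\Lambda(r,l)=0$ and $l(Mr)=(M^tl)r=r(M^tl)=0$. Then there is an element $m$ with
\begin{equation}\label{eq:m}
 lV_ir=V_im,\qquad rW_il=mW_i\qquad(1\le i\le d),
\end{equation}
and with the following additional properties:
\begin{align*}
 \text{(A)}\quad&m=z\,lr=z\,rl,\qquad Xm=m;\\
 \text{(B)}\quad&m=lr=rl=0;\\
 \text{(C)}\quad&m=lr=rl,\qquad lAr=(A+z)m,\qquad rBl=m(B+z),\qquad Xm=0 .
\end{align*}
In particular, if $m=0$, then $lL_jr=rR_jl=0$ for all $j$.
\end{lem}

\begin{proof}
In (A) put $y=\sum_jW_jlV_j$. Multiply the equation $V_irW_jl=lV_irW_j$ by $V_j$ on the right, or by $W_i$ on the left, and sum. Since $WV=1$, we get $V_iry=lV_ir$ and $rW_jl=yrW_j$. Multiplying the first of these by $W_i$ and summing gives $ry=yr$. So \eqref{eq:m} holds with $m=ry$. In (B) it holds with $m=0$. In both cases
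\[
 (M^tl)r=m-z\,lr,\qquad r(M^tl)=m-z\,rl,\qquad l(Mr)=Xm-z\,lr,
\]
and the assertions follow because $z\ne0$.

In (C) we have $lr=rl$, and \eqref{eq:m} holds with $m=lr$. Using $X^tl=\sum_iW_ilV_i+lA+Bl$ and $WV+A+B=0$, we find
\[
 (M^tl)r=lAr-(A+z)m,\qquad r(M^tl)=rBl-m(B+z),\qquad l(Mr)=Xm+lAr-(A+z)m .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{pro:flat}}

We use the algebra $\cU(\cM)$ of operators affiliated with a tracial von Neumann algebra $\cM$; see \cite[Chapter~8]{Luck}. The rank $\rk x$ is the trace of the range projection of $x$. An element is invertible if and only if its rank is one, and every finitely generated one-sided ideal is generated by a projection. Ranks of matrices over $\cU(\cM)$ are subadditive and satisfy the rank--nullity formula.

Consider the following countable list of events, each of which holds with high probability:
\begin{itemize}
\item $Z\in\Omega_\rho$, and the conclusion of Lemma~\ref{lem:exp} holds;
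\item the conclusion of Lemma~\ref{lem:sard} holds for a given rational pair $(\beta,\sigma)$;
\item a given $*$-moment of $(S,\Gamma)$ is within a given rational distance of its limit, the corresponding moment of free semicircular and circular elements.
\end{itemize}
Let $\cG_N$ be the intersection of a slowly growing number of them. Then $\P(\cG_N)\to1$, and each event in the list contains $\cG_N$ for large $N$.

We claim that there is $c_0>0$ such that, on $\cG_N$ and for large $N$,
\begin{equation}\label{eq:claim}
 \norm{Mr}_2+\norm{M^tl}_2+\nabla(r,l)\ge c_0\qquad\text{whenever }\lambda(r)=\lambda^t(l)=1 .
\end{equation}
This implies the proposition, after we discard finitely many $N$. Indeed, if $\norm r\le1$ and $\norm r_2^2\ge\delta$, then $s_k(r)^2\ge\delta/2$ for $k=\lceil\delta N/2\rceil$. So \eqref{eq:growth} gives $\lambda(r)\ge c\delta^C$, and likewise $\lambda^t(l)\ge c\delta^C$. Applying \eqref{eq:claim} to $r/\lambda(r)$ and $l/\lambda^t(l)$ yields \eqref{eq:flat}.

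Suppose that \eqref{eq:claim} fails. Then, along a subsequence, there are realizations in $\cG_N$ and normalized $r_N,l_N$ for which its left side tends to zero.

\medskip\noindent\emph{Step 1: Passage to the limit.}
Let $\cM$ be the tracial ultraproduct of the algebras $M_N$ along this subsequence, and put $\cU=\cU(\cM)$. We keep the names $V_i,W_i,A,B,L_j,R_j$ for the limits in $\cM$. By \eqref{eq:growth}, the fraction of singular values of $r_N$ above a level $K$ tends to zero as $K\to\infty$, uniformly in $N$. The truncations of $r_N$ at level $K$ therefore define elements of $\cM$ that converge in rank to some $r\in\cU$. We define $l\in\cU$ in the same way. Truncation changes $Mr_N$ and $\Lambda(r_N,l_N)$ only by matrices of small rank. Using \eqref{eq:Lambda}, we obtain
\begin{equation}\label{eq:limit}
 Mr=0,\qquad M^tl=0,\qquad\Lambda(r,l)=0 .
\end{equation}
Moreover, $r\ne0$ and $l\ne0$, because $s_{\lceil\kappa N\rceil}(r_N)$ and $s_{\lceil\kappa N\rceil}(l_N)$ tend to one.

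Let $\cU_2=\cU(\cM\,\bar\otimes\,\cM^{\mathrm{op}})$. It is a bimodule over $\cU$, with $axb$ defined as $(a\otimes b)x$. The trace of a two-sided multiplication factorizes. Hence, for bounded sequences $a_N,b_N$, the maps $x\mapsto a_Nxb_N$ converge jointly in $*$-moments, along the ultrafilter, to the elements $a\otimes b$.

\medskip\noindent\emph{Step 2: On $\cU_2$, the map $X-1$ is injective in (A), and $X$ is injective in (C).}
In (A), the $*$-distribution of $(V_i)$ is invariant under a common phase, since this is true at finite $N$. By factorization of the trace, $X=\sum_iV_i\otimes W_i$ and $\ee^{\ii\varphi}X$ have the same $*$-distribution. So the kernels of $X-\ee^{\ii\varphi}$ all have the same dimension. These kernels are linearly independent, so this dimension is zero.

In (C), write $A=A'-\ii\alpha\eps c$, where the circular element $c$ is the limit of $\Gamma_q$. It is $*$-free from $A'$ and the $V_i$. Put $y=-\ii\alpha\eps\,c\otimes1$. Rotating $c$ in the first tensor factor alone preserves the joint distribution there. Hence $\Delta(X-y+\ee^{\ii\varphi}y)$ does not depend on $\varphi$. By \eqref{eq:phase}, $\Delta(X)\ge\Delta(y)>0$, so $X$ is injective.

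\medskip\noindent\emph{Step 3: The elements $r$ and $l$ are invertible.}
Suppose that $a=\rk r$ lies in $(0,1)$. Let $P$ and $Q$ be the range projections of $r$ and $r^*$. At finite $N$, restrict $\cJ_{Z,r}$ to the directions $Y(h)$. The transpose of the resulting map is
\[
 \mathcal K_r(x,w)=\big(\Lambda(r,x),\ M^tx+(1-Q)w(1-P)\big).
\]
For our limiting $r$, the same formula defines a matrix with two columns over $\cU_2$. We bound its kernel in $\cU_2\oplus\cU_2$.

If $(x,w)$ is in the kernel, then $\Lambda(r,x)=0$ and $(M^tx)r=r(M^tx)=0$. Also $Mr=0$. So Lemma~\ref{lem:alg} applies with $x$ in place of $l$, and Step~2 forces $m=0$. Thus $xL_jr=rR_jx=0$ for all $j$. Let $P_+$ be the join of the range projections of the $L_jr$, and let $Q_+$ be the join of those of the $R_j^*r^*$. Then
\[
 x=(1-Q_+)\,x\,(1-P_+).
\]
Each tuple contains a nonzero scalar, so $P_+\ge P$ and $Q_+\ge Q$. Equality $P_+=P$ would mean $(1-P)L_jP=0$ for all $j$, which is excluded by \eqref{eq:noinv}. Therefore the possible $x$ lie in a module of dimension $(1-a)^2-\omega$, for some $\omega>0$. For $x=0$, the possible $w$ form a module of dimension $1-(1-a)^2$. We conclude that
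\[
 \rk\mathcal K_r\ge1+\omega .
\]

Fix a rational $\beta\in(0,\omega/3)$. Let $\tilde r=r\,\mathbf 1_{[1/K,K]}(|r|)$. As $K\to\infty$, this element and the range projections of $\tilde r,\tilde r^*$ converge in rank to $r,P,Q$. So for large $K$,
\[
 \rk(M\tilde r)<\beta,\qquad\rk\mathcal K_{\tilde r}>1+3\beta .
\]
Represent $\tilde r$ by matrices $\tilde r_N$ whose nonzero singular values lie in $[1/(2K),K]$. Their range projections then represent those of $\tilde r$. Along the ultrafilter, the distance from $M\tilde r_N$ to the matrices of rank at most $\beta N$ tends to zero. Moreover, more than $(1+3\beta)n$ singular values of $\mathcal K_{\tilde r_N}$ stay above some positive constant. The same is then true of $\cJ_{Z,\tilde r_N}$, since $h\mapsto Y(h)$ is bounded. This contradicts Lemma~\ref{lem:sard} for a sufficiently small rational $\sigma$. Hence $\rk r=1$.

The argument for $l$ is symmetric. Now the kernel consists of pairs $(x,w)$ with $\Lambda(x,l)=0$ and $(Mx)l=l(Mx)=0$. Lemma~\ref{lem:alg}, with $x$ in place of $r$, gives $xR_jl=lL_jx=0$. We then use \eqref{eq:noinv} for the tuple $(R_j)$, and Lemma~\ref{lem:sard} for $M^t$.

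\medskip\noindent\emph{Step 4: Conclusion.}
Apply Lemma~\ref{lem:alg} to the invertible pair in \eqref{eq:limit}. In (B) we get $lr=0$, a contradiction. In the other models we may cancel $r$, and we find
\begin{equation}\label{eq:sim}
 lV_1l^{-1}=zV_1\quad\text{in (A)},\qquad lAl^{-1}=A+z\quad\text{in (C)}.
\end{equation}

If $x,x'\in\cM$ and $x'=gxg^{-1}$ with $g\in\cU$, then $\Delta(x')\le\norm x$. To see this, let $s_t$, $0<t<1$, denote the generalized singular values \cite{FK}. They satisfy $s_{2t}((x')^k)\le s_t(g)\,s_t(g^{-1})\norm x^k$. Hence
\[
 k\log\Delta(x')=\int_0^1\log s_u\big((x')^k\big)\,\di u\le2tk\log\norm{x'}+(1-2t)\big(k\log\norm x+C_t\big).
\]
Divide by $k$, let $k\to\infty$, and then let $t\to0$.

Now take $g=l^j$ with $j\in\mathbb Z$. In (A), \eqref{eq:sim} gives $|z|^j\Delta(V_1)\le\norm{V_1}$ for all $j$. Here $\Delta(V_1)>0$, because $V_1$ is a circular element times an invertible element. This is impossible for $|z|\ne1$. In (C) we get $|jz|-\norm A\le\Delta(A+jz)\le\norm A$ for all $j$, which is impossible for $z\ne0$. This proves \eqref{eq:claim}. \qed

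\section{Proof of Proposition~\ref{pro:mu}}

Write $\xf=\sum_ik_i\otimes k_i^*$, where $k_i=d^{-1/2}c_i$ in (B). The $*$-distribution of $(k_i)$ is invariant under permutations and under multiplication of each $k_i$ by its own phase. Rotating all $k_i$ in the first tensor factor shows that $\mu$ is rotationally symmetric. Rotating only $k_2,\dots,k_d$ there and using \eqref{eq:phase} gives $\Delta(\xf)\ge\Delta(k_1)^2>0$. By \eqref{eq:brown}, $\mu$ has no atom at zero.

The same symmetries give $\tau(k_i)=0$ and $\tau(k_i^*k_j)=\delta_{ij}/d$. The distribution is also unchanged if each $k_i$ is replaced by $k_iu$, where $u$ is a free Haar unitary. For words $w,w'$ of length $m$, let $k_w,k_{w'}$ be the corresponding products. After this replacement, freeness allows us to replace the middle factor $k_i^*k_j$ of $k_w^*k_{w'}$ by its trace. Iterating, we get $\tau(k_w^*k_{w'})=\delta_{ww'}d^{-m}$. Brown's version of Weyl's inequality \cite{Brown} now yields
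\[
 \int|z|^{2m}\mu(\di z)\le\norm{\xf^m}_2^2=\sum_{w,w'}|\tau(k_w^*k_{w'})|^2=d^{-m}.
\]
Letting $m\to\infty$ gives the bound on the support. \qed

\section{Convergence of the eigenvalue distribution}

This section applies to all four models. We regard $u_\eta$ from \eqref{eq:u} as a function of $Z$, and we put
\[ g_\eta(Z)=u_\eta(Z)-u_0(Z)\in[0,\infty]. \]

\subsection{Small eigenvalues of $\mathbf H^z$}

\begin{pro}[Small singular values]\label{pro:wegner}
Let $z,\eps,Z$ and $\cG_N$ be as in Proposition~\ref{pro:flat}. Let $\delta(\eta)$ be the fraction of singular values of $X(Z)-z$ in $[0,\eta]$. There are $c,C>0$ such that, for all $N$ and all $\eta\in(0,1]$,
\[
 \E\big[\mathbf 1_{\cG_N}\delta(\eta)\big]\le C\eta^c,\qquad\E\big[\mathbf 1_{\cG_N}g_\eta(Z)\big]\le C\eta^c .
\]
\end{pro}

\begin{proof}
Let $\partial_a$ denote the holomorphic derivatives with respect to the $qn$ entries of $Z$. Put $E_a=\partial_aX$ and $\cS[y]=N^{-1}\sum_aE_ayE_a^*$. Since $M$ is holomorphic, the function $F=2u_\eta$ satisfies
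\[
 \partial_aF=\tr\big[(M^*M+\eta^2)^{-1}M^*E_a\big],\qquad\frac1N\sum_a\bar\partial_a\partial_aF=\tr\big(v_1\cS[v_2]\big),
\]
with $v_1,v_2$ from \eqref{eq:v}. The first formula shows that, on $\Omega_{3\rho}$ and for every direction $Y$,
\[
 \Big|\sum_aY_a\partial_aF\Big|\le\frac{\norm{\di X[Y]}_2}{2\eta}\le\frac{C\norm Y_2}\eta .
\]
Let $0\le\chi\le1$ be equal to one on $\Omega_\rho$, equal to zero outside $\Omega_{2\rho}$, and $C$-Lipschitz in operator norm. Its Euclidean gradient is then bounded by $C$. Integration by parts in $\Gamma$ gives
\begin{equation}\label{eq:upper}
 \E\big[\chi\tr(v_1\cS[v_2])\big]=\frac1\eps\,\E\Big[\chi\sum_a\Gamma_a\partial_aF\Big]-\frac1N\,\E\Big[\sum_a\bar\partial_a\chi\,\partial_aF\Big]\le\frac C\eta .
\end{equation}

For the lower bound, fix a realization in $\cG_N$ with $\delta=\delta(\eta)>0$. Let $\Pi_1$ and $\Pi_2$ be the spectral projections of $MM^*$ and $M^*M$ for $[0,\eta^2]$. Then $\Pi_i\le2\eta v_i$. Because $M$ is square,
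\[ \tr\Pi_1=\tr\Pi_2=\delta . \]
Let $\Xi_1,\Xi_2$ be auxiliary independent Ginibre matrices, and put $r=\Pi_2\Xi_2$ and $l=(\Pi_1\Xi_1)^*$. Then $\norm{Mr}_2\le\eta\norm r_2$ and $\norm{M^tl}_2\le\eta\norm l_2$. Since $\nabla(r,l)^2=N\sum_a|\tr(l\,E_ar)|^2$, averaging over $\Xi_1,\Xi_2$ gives
\begin{equation}\label{eq:avg}
 \E_\Xi\nabla(r,l)^2=\tr\big(\Pi_1\cS[\Pi_2]\big)\le4\eta^2\tr\big(v_1\cS[v_2]\big).
\end{equation}
We have $\E_\Xi\norm r_2^2=\delta$, and the Paley--Zygmund inequality gives $\norm r_2^2\ge\delta/2$ with probability at least $1/8$. As $r$ is a conditional expectation of $\Xi_2$, we also have $\E_\Xi\norm r\le\E\norm{\Xi_2}\le C$. The same holds for $l$. So, with probability at least $1/256$, both matrices have operator norm at most $16C$ and squared $2$-norm at least $\delta/2$. On this event Proposition~\ref{pro:flat} gives $c\delta^{C_1}\le\eta+\nabla(r,l)$. Together with \eqref{eq:avg}, this shows that on $\cG_N$,
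\[
 \delta^{2C_1}\le C\eta^2\big(1+\tr(v_1\cS[v_2])\big).
\]
We may assume $C_1\ge1$. By \eqref{eq:upper} and Jensen's inequality, $\E[\mathbf 1_{\cG_N}\delta(\eta)]\le C\eta^{1/(2C_1)}$. This bound is trivial for $\eta>1$. The second assertion now follows from
\[
 g_\eta=\int_0^\infty\frac{\eta^2}{s(s^2+\eta^2)}\,\delta(s)\,\di s .\qedhere
\]
\end{proof}

\subsection{The limiting law}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:def}]
The $*$-moments of $X(S)$ converge in probability to those of $\xf$. In (D) this is assumed. In (A)--(C) it follows from asymptotic freeness and the factorization of the trace; in (A) we also approximate $(G^*G)^{-1/2}$ by polynomials, uniformly on $\Omega_0$. Since $X$ is bounded on $\Omega_0$,
\begin{equation}\label{eq:conv}
 u_\eta(S)\to U_\eta\quad\text{in probability, for every }\eta>0 .
\end{equation}
Fix $z$ with $|z|\notin\{0,1\}$ and $U_0>-\infty$. By \eqref{eq:brown}, this excludes only a null set.

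Let $S'$ be an independent copy of $S$, and put $Z(\theta)=\cos\theta\,S+\sin\theta\,S'$ for $\theta\in\C$. For real $\theta$ this has the law of $S$. Comparing the variances of the Hermitian and anti-Hermitian parts shows that $Z(\ii t)$ has the law of $S+\eps\Gamma$ with $\eps=\sqrt2\sinh t$. Let $t>0$ be small and $\cE=\{S\in\Omega_0,\ \norm{S'}\le3\}$. On $\cE$, and for $|\theta|\le2t$, we have $Z(\theta)\in\Omega_\rho$ and
\begin{equation}\label{eq:lip}
 |u_\eta(Z(\theta))-u_\eta(S)|\le C_0t/\eta .
\end{equation}
Here and below, $C_0$ denotes constants that do not depend on $t$, $\eta$ or $N$.

Let $\nu$ be the harmonic measure of the half disk $\{|\theta|<2t,\ \operatorname{Im}\theta>0\}$ seen from $\ii t$. The mass $\nu_0>0$ of the diameter $I=[-2t,2t]$ is an absolute constant. On $\cE$, the function $u_0(Z(\theta))=n^{-1}\log|\det M|$ is subharmonic in $\theta$, so $u_0(Z(\ii t))\le\int u_0(Z(\theta))\,\nu(\di\theta)$. Using \eqref{eq:lip} and $g_\eta\ge0$, we obtain
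\[
 \int_Ig_\eta(Z(\theta))\,\nu(\di\theta)\le g_\eta(Z(\ii t))+C_0t/\eta\qquad\text{on }\cE .
\]
Since $\nu(I)\le1$, the inequality remains true with $1\wedge g_\eta$ in place of $g_\eta$. Taking expectations gives
\begin{equation}\label{eq:back}
 \nu_0\,\E\big[1\wedge g_\eta(S)\big]\le\E\big[\mathbf 1_{\cE'}\big(1\wedge g_\eta(S+\eps\Gamma)\big)\big]+C_0t/\eta+o(1),
\end{equation}
where $\cE'=\{S\in\Omega_0,\ \norm\Gamma\le3\}$ holds with high probability.

Let $0<\eta'<\eta\le1$ and write $g_\eta=(u_\eta-u_{\eta'})+g_{\eta'}$. On $\cE'$ we have $u_\eta(S+\eps\Gamma)\le u_\eta(S)+C_0t/\eta$. The function $\xi\mapsto u_{\eta'}(S+\xi\eps\Gamma)$ is subharmonic near $|\xi|\le1$. Both $\cE'$ and the law of $\Gamma$ are invariant under a phase rotation of $\Gamma$. Therefore
\[
 \E\big[\mathbf 1_{\cE'}u_{\eta'}(S+\eps\Gamma)\big]\ge\E\big[\mathbf 1_{\cE'}u_{\eta'}(S)\big].
\]
We insert these two bounds into \eqref{eq:back}, and use \eqref{eq:conv} and Proposition~\ref{pro:wegner}. The result is
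\[
 \nu_0\limsup_{N\to\infty}\E\big[1\wedge g_\eta(S)\big]\le U_\eta-U_{\eta'}+C(\eta')^c+C_0t/\eta ,
\]
where $c$ and $C$ depend on $t$. Let $\eta'\to0$, and then $t\to0$. The right side becomes $U_\eta-U_0$, which tends to zero with $\eta$. Combined with \eqref{eq:conv}, this proves that $u_0(S)\to U_0$ in probability for almost every $z$.

As functions of $z$, the quantities $u_0(S)$ and $U_0$ are the logarithmic potentials of $\mu_X$ and $\mu$. On $\{S\in\Omega_0\}$ these measures are supported in a fixed disk, so the potentials are bounded in $L^2$ on every compact set. By uniform integrability, $u_0(S)\to U_0$ in $L^1_{\mathrm{loc}}(\C)$ in probability. For $f\in C_c^2(\C)$ we conclude that
\[
 \int f\,\di\mu_X-\int f\,\di\mu=\frac2\pi\int_\C\partial_z\partial_{\bar z}f(z)\,\big(u_0(S)-U_0\big)\,\di^2z\longrightarrow0
\]
in probability. This proves both theorems.
\end{proof}

\appendix
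\section{Proof of Proposition~\ref{pro:flat} for model (D)}\label{app}

A general $D$ does not preserve small rank, so Lemma~\ref{lem:growth} is not available. For large $d$ we can use a direct net argument instead. Let $|x|=\sqrt N\norm x_2$ and
\[
 b_j(x)^2=\sum_{k\ge2^j}s_k(x)^2,\qquad j\ge0 .
\]
Choose the integer $J$ with $N/32<2^J\le N/16$.

\medskip\noindent\emph{Step 1: Expansion.}
Let $(T_i)$ be $(W_i)$ or $(W_i^*)$. For $d\ge d_0$, with high probability,
\begin{equation}\label{eq:A1}
 \sum_i|QT_iP|^2\ge k/256
\end{equation}
for all $k\ge1$, all projections $P$ of rank $k$, and all projections $Q$ of corank at most $\min(32k,31N/32)$.

Indeed, for fixed $P,Q$ the left side is a sum of at least $dkN/32$ squared moduli of independent complex Gaussians with a common variance at least $1/(dN)$. So it exceeds $k/64$ except with probability $\ee^{-cdkN}$. With high probability $\norm{\sum_iT_i^*T_i}\le9$. Then the square root of the left side is $C\sqrt k$-Lipschitz in $(P,Q)$ for the operator norm. Nets of small constant mesh have size $\ee^{CkN}$. All these constants are absolute, so a union bound proves \eqref{eq:A1} for an absolute $d_0$.

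Write $xx^*=\sum_k(s_k^2-s_{k+1}^2)P_k$, where $P_k$ is a projection of rank $k$ and $s_{N+1}=0$. Applying \eqref{eq:A1} to the terms with $k\ge2^j$ gives
\begin{equation}\label{eq:A2}
 \sum_i|QT_ix|^2\ge b_j(x)^2/256\qquad\text{if $Q$ has corank at most }\min(32\cdot2^j,31N/32).
\end{equation}
From now on we condition on $S$ and on a matrix $W$ that satisfies \eqref{eq:A2}.

\medskip\noindent\emph{Step 2: A small ball estimate.}
Let $\xi$ be a complex Gaussian vector with arbitrary mean and with covariance eigenvalues $\lambda_1\ge\lambda_2\ge\dots$. For $m\ge1$ and $h>0$,
\begin{equation}\label{eq:A3}
 \P(|\xi|\le h)\le\Big(\ee h^2\Big/\sum_{i\ge m}\lambda_i\Big)^m .
\end{equation}
To see this, bound the probability by $\ee^{sh^2}\prod_i(1+s\lambda_i)^{-1}$ with $s=m/h^2$. The product $\prod_i(1+s\lambda_i)$ is at least $s^m$ times the $m$-th elementary symmetric function of the $\lambda_i$, and that function is at least $(\sum_{i\ge m}\lambda_i)^m/m!$.

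For fixed $x$, the matrix $Mx$ is Gaussian. Its covariance eigenvalues are those of $\frac{\eps^2}{dN}\sum_iW_i^*x^*xW_i$, each repeated $N$ times. Use \eqref{eq:A2} for $x^*$, with $Q$ of corank $11\cdot2^j$, and \eqref{eq:A3} with $m=11\cdot2^jN$. We get
\begin{equation}\label{eq:A4}
 \P(|Mx|\le h)\le\big(Ch/b_j(x)\big)^{22\cdot2^jN},\qquad0\le j<J .
\end{equation}
The same holds for $M^tx$, whose covariance is given by $\sum_iW_ixx^*W_i^*$.

\medskip\noindent\emph{Step 3: Nets.}
For $\vartheta\in(0,1/2)$ and $j<J$ let
\[
 \mathcal B_j=\big\{x:\ b_j(x)=1,\quad b_{j+1}(x)\le\vartheta,\quad b_i(x)\le\vartheta^{i-j}\text{ for }i\le j\big\}.
\]
The matrices of rank at most $k$ with $|x|\le R$ have an $h$-net of size $(9R/h)^{5Nk}$ for $h\le R$. This follows by taking nets for the three factors of the singular value decomposition, as in \cite[Lemma~3.1]{CP}. For $x\in\mathcal B_j$ and $i\le j$, approximate the part of $x$ with singular value indices in $[2^i,2^{i+1})$ to precision $2^{i-j}\vartheta$. The remaining part has norm at most $\vartheta$. Since $\sum_{i\le j}2^i(j-i+1)\le4\cdot2^j$, the set $\mathcal B_j$ contains a $6\vartheta$-net of itself of size $(9/\vartheta)^{20\cdot2^jN}$.

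On $\Omega_\rho$ we have $\norm M\le C$. By \eqref{eq:A4}, the probability that $Z\in\Omega_\rho$ and $|Mx|\le\vartheta$ for some $x\in\mathcal B_j$ is at most $(C\vartheta^2)^{2^jN}$. Fix $\vartheta$ small. Then, with high probability,
\begin{equation}\label{eq:A5}
 |Mx|>\vartheta\quad\text{and}\quad|M^tx|>\vartheta\qquad\text{for all }j<J\text{ and }x\in\mathcal B_j .
\end{equation}
Let $\cG_N$ be the event that $Z\in\Omega_\rho$ and that \eqref{eq:A2} and \eqref{eq:A5} hold.

\medskip\noindent\emph{Step 4: Conclusion.}
Let $\norm r\le1$ and $|r|^2\ge\delta N$. Let $j$ be the first index below $J$ with $b_{j+1}(r)<\vartheta b_j(r)$, and put $j=J$ if there is none. We have $b_i(r)\ge|r|/2$ whenever $2^i\le1+\delta N/2$, and at most $\log_2(1/\delta)$ further indices are needed to reach $J$. Hence $b_j(r)\ge c\delta^C\sqrt N$.

If $j<J$, then $r/b_j(r)\in\mathcal B_j$, and \eqref{eq:A5} gives $\norm{Mr}_2\ge c\delta^C$. The same argument applies to $l$. So \eqref{eq:flat} holds unless both $b_J(r)$ and $b_J(l)$ are at least $c\delta^C\sqrt N$. In that case $s_{2^J}(r)\ge c\delta^C$. Let $Q$ project onto the first $2^J$ right singular vectors of $r$. Varying only $V$ and using \eqref{eq:A2}, we obtain
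\[
 C\,\nabla(r,l)^2\ge\sum_i\norm{rW_il}_2^2\ge\frac{s_{2^J}(r)^2}N\sum_i|QW_il|^2\ge c\,\delta^{4C}.
\]
This proves \eqref{eq:flat}. \qed

\end{document}
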